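# Special valuations on affine log Calabi–Yau varieties: intrinsic criteria and the failure of maximality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Y. Liu proved that finite generation and specialness of an lc place of an affine log Calabi–Yau variety $U$ do not depend on the compactification. He also proved that a finitely generated lc place is special exactly when it is maximal for the order defined by $\mathcal O(U)$. We characterize both properties directly in terms of $\mathcal O(U)$, with no finite generation hypothesis, and thereby prove one conjecture of Liu. He further conjectured that every maximal lc place is finitely generated. We prove this in dimension at most two and disprove it in every higher dimension. As a consequence, there are graded sequences of ideals whose log canonical threshold is computed by no finitely generated valuation.

## 1. Introduction

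We work over an algebraically closed field $k$ of characteristic zero. Following [Liu], an *affine log Calabi–Yau variety* is a klt variety $U=X\setminus D$, where $(X,D)$ is a projective lc pair, $K_X+D\sim_{\mathbb Q}0$, and $D$ is reduced and is the support of an effective ample divisor. Put $A=\mathcal O(U)$. The cone complex $U^{\rm trop}$ of lc places of $(X,D)$ depends only on $U$.

Choose $0\le\Delta\le D$ with $(X,\Delta)$ klt and $-K_X-\Delta$ ample. Let $R$ be the section ring of a sufficiently divisible multiple of $-K_X-\Delta$. A valuation $v\in U^{\rm trop}$ is *finitely generated* if $\operatorname{gr}_vR$ is a finitely generated $k$-algebra. It is *special* if moreover $(X_v,\Delta_v)$ is klt. Here $X_v=\operatorname{Proj}\operatorname{gr}_vR$, and $\Delta_v$ is defined by the initial ideals of the components of $\Delta$, as in [LXZ, §4].

Write $v\preceq w$ if $v(f)\le w(f)$ for all $f\in A$. Call $v$ *maximal* if it is maximal in $U^{\rm trop}$ for this order.

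### Known results

Liu–Xu–Zhuang [LXZ] and Xu–Zhuang [XZ25] characterized special valuations by the existence of suitable complements or birational models. The strongest intrinsic results I know are due to Liu.

* [Liu, Theorem 1.1]: finite generation and specialness are independent of $(X,D;\Delta)$.
* [Liu, Theorem 1.3]: special valuations are maximal, and a maximal valuation *that is finitely generated* is special.

The first result gives no criterion in terms of $A$, and the second assumes finite generation. Liu proposed two conjectures to close these gaps.

* [Liu, Conjecture 6.2]: $\operatorname{gr}_vR$ is finitely generated if and only if $\operatorname{gr}_vA$ is. He notes that "only if" is easy.
* [Liu, Conjecture 6.3]: every maximal valuation is finitely generated.

### New results

For a finite set $S\subset A\setminus\{0\}$, put
$$P_S(v)=\{w\in U^{\rm trop}: w(f)\ge v(f)\text{ for all }f\in S\}.$$
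A *tangent vector* at $v$ is a vector $u$ such that $v+\varepsilon u$ lies in a fixed cone of $U^{\rm trop}$ for all small $\varepsilon\geq0$. Let $\partial_uf$ be the right derivative of $\varepsilon\mapsto(v+\varepsilon u)(f)$ at $0$.

**Theorem A.** *Let $U$ be an affine log Calabi–Yau variety and let $v\in U^{\rm trop}$.*

*(1) $v$ is finitely generated if and only if $\operatorname{gr}_vA$ is finitely generated.*

*(2) The following are equivalent.*

* *(a) $v$ is special.*
* *(b) $\operatorname{gr}_vA$ is finitely generated and $\operatorname{Spec}\operatorname{gr}_vA$ is klt.*
* *(c) $P_S(v)=\{v\}$ for some finite $S$.*
* *(d) $v$ is an isolated point of $P_S(v)$ for some finite $S$.*
* *(e) For every nonzero tangent vector $u$ at $v$, some $f\in A\setminus\{0\}$ has $\partial_uf<0$.*

Part (1) is Conjecture 6.2. The criteria involve only $A$ and $U^{\rm trop}$, so Theorem A contains [Liu, Theorem 1.1]. Conditions (c)–(e) replace the finite generation hypothesis of [Liu, Theorem 1.3] by a first-order form of maximality. From dimension three on, plain maximality is not enough.

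**Theorem B.**

*(1) If $\dim U\le2$, every maximal valuation is special.*

*(2) The variety*
$$U=\mathbb A^3\setminus\{xyz=x^2+y^2+x^4\}$$
*is an affine log Calabi–Yau threefold. It has uncountably many pairwise non-proportional maximal valuations that are not finitely generated. For every $n\geq 3$, the variety $U\times\mathbb G_m^{n-3}$ also has such valuations.*

Xu [Xu20] proved that the log canonical threshold of a graded sequence of ideals is always computed by some quasi-monomial valuation. For the problem of finite generation of such valuations, see [Zh, Question 6.24] and the discussion in [XZ26, ¶42]. We show that Xu's theorem fails with "finitely generated" in place of "quasi-monomial", even at a smooth point.

**Corollary C.** *Let $o\in Y$ be the origin of $\mathbb A^4$, or the origin of the klt threefold*
$$\{xyz=y^2+x^4+t^{2m}x^2+t^{4m+1}\}\subset\mathbb A^4,\qquad m\gg0 .$$
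*There is a graded sequence $\mathfrak a_\bullet$ of $\mathfrak m_o$-primary ideals whose log canonical threshold is computed by a unique valuation $v$ up to scaling, and $\operatorname{gr}_v\mathcal O_{Y,o}$ is not finitely generated.*

Theorem A uses the valuatively independent bases of Blum–Liu [BL]. The threefold counterexample is independent of Theorem A. Its proof uses only classical facts about quiver representations.

## 2. Preliminaries

Write $R=\bigoplus_m A_m$, where $A_m=H^0(X,mL)\subset A$ and $L=l(D-\Delta)$ is Cartier. The support of $L$ is $D$, so $A=\bigcup_m A_m$. Let $s\in R_1$ be the element $1\in A_1$. Up to a shift of grading,
$$\operatorname{gr}_vR=\bigoplus_m\operatorname{gr}_vA_m,\qquad \operatorname{gr}_vA=\operatorname{gr}_vR/(s-1).\tag{1}$$

A dlt modification of $(X,D)$ presents $U^{\rm trop}$ as a finite union of simplicial cones of monomial valuations. For $0\ne f\in A$, the function $w\mapsto w(f)$ is, on each cone, the minimum of finitely many integral linear forms. In particular it is concave. We say that $f$ is *linear* on a subcone if this function is. Since $U$ is klt, no nontrivial $w\in U^{\rm trop}$ is nonnegative on $A$.

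Below, $\rho$ always denotes a rational simplicial cone contained in a cone of $U^{\rm trop}$, and $\rho^\circ$ denotes its relative interior. We use the following fact repeatedly.

$(*)$ A nonnegative concave function on $\rho$ that vanishes at a point of $\rho^\circ$ vanishes identically.

**Lemma 1.** *Let $S\subset A\setminus\{0\}$ be finite.*

*(i) Every nontrivial $v$ lies in $\rho^\circ$ for some $\rho$ on which all $f\in S$ are linear.*

*(ii) $v$ is isolated in $P_S(v)$ if and only if no nonzero tangent vector $u$ at $v$ has $\partial_uf\ge0$ for all $f\in S$.*

*(iii) If all $f\in S$ are linear on $\rho$, then whether $w$ is isolated in $P_S(w)$ does not depend on $w\in\rho^\circ$.*

*Proof.* Integral forms that agree at $v$ agree on the smallest rational subspace containing $v$. So (i) holds for any sufficiently small $\rho$ around $v$ in that subspace. Part (ii) follows from piecewise linearity.

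For (iii), all points of $\rho^\circ$ have the same tangent vectors. On a cone containing $\rho$, write the function of $f\in S$ as a minimum of linear forms. By $(*)$, a form that attains the minimum at one point of $\rho^\circ$ attains it on all of $\rho$. So $\partial_uf$ is the same at all points of $\rho^\circ$, and (ii) applies. ∎

We quote two results.

**Valuative independence** [BL, Theorem 1.1]. There is a basis $\Theta$ of $A$ such that
$$w\Big(\sum c_\theta\theta\Big)=\min_{c_\theta\ne0}w(\theta)\qquad\text{for all }w\in U^{\rm trop}.$$

We fix such a basis. The components of $D$ are lc places, so $\Theta\cap A_m$ is a basis of $A_m$. For the same reason, the ideal in $R$ of each component of $D$ is spanned in each degree by elements of $\Theta$.

**Multi-degenerations** ([Xu21, Theorem 1.3] and [BL, Proposition 3.17], in the form recalled in [Liu, §§2.4, 2.6]). Let $v_i=\operatorname{ord}_{E_i}\in U^{\rm trop}$ for $1\le i\le r$. The $k[t_1,\dots,t_r]$-algebra
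$$\bigoplus_{m\ge0}\ \bigoplus_{\lambda\in\mathbb Z^r}\{f\in A_m: v_i(f)\ge\lambda_i\text{ for all }i\}\,t_1^{-\lambda_1}\cdots t_r^{-\lambda_r}\tag{2}$$
is finitely generated. Let $\mathfrak X\to\mathbb A^r$ be its Proj, and let $\mathfrak D$ and $\Delta_{\mathfrak X}$ be the closures of $D\times\mathbb G_m^r$ and $\Delta\times\mathbb G_m^r$. Then $(\mathfrak X,\mathfrak D)\to\mathbb A^r$ is a family of slc pairs with $K_{\mathfrak X}+\mathfrak D\sim_{\mathbb Q}0$, and $-K_{\mathfrak X}-\Delta_{\mathfrak X}$ is $\mathbb Q$-Cartier and relatively ample.

## 3. Proof of Theorem A

Liu [Liu, §3.5] related the order $\preceq$ to the lc places of a degeneration with integral central fibre. The next lemma drops integrality and adds a connectedness statement.

**Lemma 2.** *Let $v_1,\dots,v_r$ be as above. For $\theta\in\Theta$ put $F(\theta)=\sum_iv_i(\theta)$, and let*
$$\Sigma=\{w\in U^{\rm trop}:w(\theta)\ge F(\theta)\text{ for all }\theta\in\Theta\}.$$

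*(i) $\Sigma$ is connected, and finitely many of these inequalities define it.*

*(ii) For every $\theta$, some $w\in\Sigma$ has $w(\theta)=F(\theta)$.*

*(iii) Suppose $F=v'|_\Theta$ for some $v'\in U^{\rm trop}$. Then $v'$ is finitely generated, and*
$$v'\text{ is special}\iff \operatorname{Spec}\operatorname{gr}_{v'}A\text{ is klt}\iff\Sigma=\{v'\}.$$

*Proof.* The degree $m$ part of (2) is free over $k[t_1,\dots,t_r]$, with basis $\theta\prod_i t_i^{-v_i(\theta)}$ for $\theta\in\Theta\cap A_m$. Restrict to the diagonal $t_1=\dots=t_r=t$. This gives a family $(\mathcal X,\mathcal D;\Delta_{\mathcal X})\to\mathbb A^1$ with
$$\mathcal X=\operatorname{Proj}\bigoplus_m\bigoplus_{\theta\in\Theta\cap A_m}k[t]\,t^{-F(\theta)}\theta .$$
The fibre $\mathcal X_0$ is reduced, so $\mathcal X$ is normal. The pair $(\mathcal X,\mathcal D+\mathcal X_0)$ is lc by inversion of adjunction.

This pair is crepant birational to $(X\times\mathbb A^1,\,D\times\mathbb A^1+X\times0)$. Indeed, both log canonical divisors are $\mathbb Q$-linearly trivial and the pairs agree over $\mathbb G_m$, so their log discrepancies differ by a constant multiple of the order of $t$. Both pairs are lc and have an lc place over $t=0$, so the constant is zero. Hence the lc places of $(\mathcal X,\mathcal D+\mathcal X_0)$ are the Gauss extensions $w_c$, where $w\in U^{\rm trop}$ and $w_c(t)=c\ge0$.

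The displayed basis shows that $s$ is a nonzerodivisor modulo $t$. Therefore $\operatorname{div}(s)=l(\mathcal D-\Delta_{\mathcal X})$. The complement of this divisor is
$$\mathcal U=\operatorname{Spec}\mathcal A,\qquad \mathcal A=\bigoplus_{\theta\in\Theta}k[t]\,t^{-F(\theta)}\theta .$$
Thus $(\mathcal X,\Delta_{\mathcal X}+\mathcal X_0)$ and $(\mathcal U,\mathcal U_0)$ have the same lc places, namely the $w_c$ that are nonnegative on $\mathcal A$. Such a place is trivial if $c=0$. Those with $c=1$ correspond exactly to the points $w\in\Sigma$. So $\Sigma$ is the dual complex of $(\mathcal X,\Delta_{\mathcal X}+\mathcal X_0)$.

(i) On a dlt modification of this pair, the coefficient-one part of the boundary is the entire reduced fibre over $0$. This fibre is connected, so $\Sigma$ is connected. Finitely many inequalities suffice because $\mathcal A$ is finitely generated.

(ii) The element $t^{-F(\theta)}\theta$ is nonzero in the reduced ring $\mathcal A/t\mathcal A$. So it has order zero along some component of $\mathcal U_0$. The order of vanishing along that component is $w_1$ for some $w\in\Sigma$.

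(iii) In this case $\mathcal X$ is the Rees degeneration of $v'$. So $\operatorname{gr}_{v'}R$ is finitely generated, the central fibre of $(\mathcal X,\Delta_{\mathcal X})$ is $(X_{v'},\Delta_{v'})$, and $\mathcal U_0=\operatorname{Spec}\operatorname{gr}_{v'}A$. Since $\Sigma$ is connected and contains $v'$, each of $(\mathcal X,\Delta_{\mathcal X}+\mathcal X_0)$ and $(\mathcal U,\mathcal U_0)$ is plt exactly when $\Sigma=\{v'\}$. Now apply inversion of adjunction [KM, 5.50–5.51]. ∎

**Lemma 3.** *Suppose every $\theta\in\Theta$ is linear on $\rho$. Then $\operatorname{gr}_wA$, $\operatorname{gr}_wR$, and the initial ideals of the components of $D$ are independent of $w\in\rho^\circ$.*

*Proof.* Write $\theta\theta'=\sum c_{\theta''}\theta''$. The initial forms of the elements of $\Theta$ are a basis of $\operatorname{gr}_wA$. Their product is obtained by keeping the terms for which $w(\theta'')-w(\theta)-w(\theta')=0$. When $c_{\theta''}\neq0$, this expression is linear and nonnegative on $\rho$. By $(*)$, the terms kept are the same for all $w\in\rho^\circ$. The remaining objects are spanned, degree by degree, by subsets of $\Theta$ that do not depend on $w$. ∎

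**Lemma 4.** *If $v$ is nontrivial and $\operatorname{gr}_vA$ is finitely generated, then $v\in\rho^\circ$ for some $\rho$ on which every $\theta\in\Theta$ is linear.*

A similar convexity argument appears in [Li].

*Proof.* Choose $f_1,\dots,f_p$ whose initial forms generate $\operatorname{gr}_vA$. Choose $\rho$ with $v\in\rho^\circ$ on which they are linear.

Fix $\theta\in\Theta$. Its initial form is a linear combination of initial forms of monomials $g$ in the $f_j$ with $v(g)=v(\theta)$. So $\theta$ occurs in the expansion of at least one such $g$. By valuative independence, $w(\theta)-w(g)\ge0$ on $\rho$. This function is concave and vanishes at $v$, so it is zero by $(*)$. Hence $\theta$ is linear on $\rho$. ∎

*Proof of Theorem A.* The trivial valuation satisfies all the conditions, with $S$ a generating set of $A$. So assume $v$ is nontrivial. Given $\rho$, let $v_1,\dots,v_r$ be its primitive generators, put $v'=\sum v_i\in\rho^\circ$, and define $F$ and $\Sigma$ as in Lemma 2.

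*Part (1), and (a)⇔(b).* If $\operatorname{gr}_vR$ is finitely generated, so is $\operatorname{gr}_vA$, by formula (1). Conversely, suppose $\operatorname{gr}_vA$ is finitely generated, and take $\rho$ from Lemma 4. Then $F=v'|_\Theta$, and $v$ and $v'$ have the same degenerations by Lemma 3. Lemma 2(iii) gives both statements.

*(a)⇒(d).* With the same $\rho$, Lemma 2(iii) gives $\Sigma=\{v'\}$. By Lemma 2(i), $P_S(v')=\{v'\}$ for some finite $S\subset\Theta$. Apply Lemma 1(iii).

*(d)⇒(a).* Choose $\rho$ with $v\in\rho^\circ$ on which all $f\in S$ are linear. By Lemma 1(iii), $v'$ is isolated in $P_S(v')$.

Concavity gives $v'\in\Sigma$. Also $\Sigma\subset P_S(v')$. Indeed, if $w\in\Sigma$ and $f=\sum c_\theta\theta\in S$, then
$$w(f)=\min_{c_\theta\ne0}w(\theta)\ge\min_{c_\theta\ne0}\sum_iv_i(\theta)\ge\sum_iv_i(f)=v'(f).$$
Since $\Sigma$ is connected, it follows that $\Sigma=\{v'\}$.

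Lemma 2(ii) now gives $v'(\theta)=\sum_i v_i(\theta)$ for every $\theta$. Apply $(*)$ to the difference between $w\mapsto w(\theta)$ and the linear interpolation of its values at the $v_i$. This shows that every $\theta$ is linear on $\rho$. By Lemma 2(iii), $v'$ is special. By Lemma 3, so is $v$.

*(d)⇔(e).* This follows from Lemma 1(ii) and compactness of the set of unit tangent vectors.

*(c)⇔(d).* One direction is trivial. Assume (d), and enlarge $S$ so that it generates $A$. Then $P_S(v)$ is compact, because a recession direction would be a nontrivial lc place that is nonnegative on $A$. So $P_S(v)\setminus\{v\}$ is compact. The valuation $v$ is special, hence maximal by [Liu, Theorem 1.3]. Therefore the open sets $\{w: w(f)<v(f)\}$ cover $P_S(v)\setminus\{v\}$. Adding finitely many $f$ to $S$ gives (c). ∎

## 4. Surfaces: proof of Theorem B(1)

A maximal divisorial valuation is special by Lemma 2(iii) with $r=1$. So let $\dim U=2$, and let $v$ be maximal of rational rank two. Since $v\not\preceq v_{\rm triv}$, some nonzero $f\in A$ has $v(f)>0$. All functions in this section are nonzero.

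**Step 1.** *If $w\in U^{\rm trop}$ is not a multiple of $v$, then some $g\in A$ has $v(g)>0>w(g)$.*

Suppose not, and put $\lambda=\inf\{w(g)/v(g):v(g)>0\}\ge0$. Take $g,h\in A$ with $v(h)\le0<v(g)$. For positive integers $a,b$ with $a/b>-v(h)/v(g)$, we have $v(g^ah^b)>0$, and hence $w(g^ah^b)\ge0$. It follows that $w(h)\ge v(h)\,w(g)/v(g)$.

Thus $w\ge\lambda v$ on all of $A$. Since $w$ is nontrivial, $\lambda>0$. Maximality gives $w=\lambda v$, a contradiction.

**Step 2: contractions.** On a dlt modification $Y_0$ of $(X,D)$, the valuation $v$ is monomial at a smooth point $p_0$ where two boundary curves $E_0^\pm$ cross. Blow up the centre of $v$ repeatedly. This gives surfaces $Y_n$ on which the centre $p_n$ lies on two boundary curves $E_n^\pm$. We label them so that $E_n^\pm$ is on the same side of $p_n$ as $E_0^\pm$. Since $v$ is irrational, the cones $\sigma_n$ spanned by $\operatorname{ord}_{E_n^\pm}$ shrink to the ray of $v$.

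Let $G_n$ be the union of the other components of $Y_n\setminus U$. Every $g\in A$ with $v(g)>0$ is regular on $Y_n\setminus G_n$ for $n\gg0$. Apply this to $f$ and to $f^N$ times each generator of $A$, with $N$ large. We find that $G_n$ is big for $n\gg0$.

Hence some connected component $C_n$ of $G_n$ supports a divisor of positive square. By Perron–Frobenius applied to its intersection matrix, $C_n$ is the support of an effective Cartier divisor that is positive on each of its components. This divisor is semiample [Laz, Example 1.2.30]. It defines a proper birational morphism
$$\pi_n:Y_n\setminus C_n\to Z_n$$
to a normal affine surface, contracting exactly the complete curves disjoint from $C_n$. In particular $G_n\setminus C_n$ is contracted, so $\mathcal O(Y_n\setminus G_n)=\mathcal O(Z_n)$.

**Step 3.** *For $n\gg0$, the map $\pi_n$ is an isomorphism near $p_n$.*

By Step 1 there are $g^\pm\in A$ with $v(g^\pm)>0$ and with a pole along $E_0^\pm$. For all $n$ beyond some $n_1$, we have $E_n^\pm\neq E_0^\pm$ and $g^\pm\in\mathcal O(Z_n)$. Therefore $E_0^\pm\subset C_n$. The chain of curves strictly between $E_0^\pm$ and $E_n^\pm$ then also lies in $C_n$. So both $E_n^\pm$ meet $C_n$ and are not contracted.

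For $n\ge n_1$, the curve $C_n$ contains the transform of $C_{n_1}$. So every non-boundary curve contracted by $\pi_n$ is the strict transform of one of the finitely many curves contracted by $\pi_{n_1}$. For $n\gg0$, a local equation of each of these curves is linear on $\sigma_n$, which means that its strict transform misses $p_n$. Thus no contracted curve passes through $p_n$.

**Step 4.** Fix $h\in A$ with $v(h)<0$. Take $n$ so large that Step 3 holds, $h$ is linear on $\sigma_n$, and $h$ is negative on both rays of $\sigma_n$. By Step 3, $\mathcal O(Z_n)\subset A$ contains local equations $a^\pm$ of $E_n^\pm$ at $p_n$.

The functions $w(a^\pm)$ are the coordinates on $\sigma_n$, and $w(h)$ is a linear combination of them with negative coefficients. So $P_S(v)\cap\sigma_n=\{v\}$ for $S=\{a^+,a^-,h\}$. By Theorem A, $v$ is special. ∎

## 5. The counterexample: proof of Theorem B(2)

### 5.1. The threefold

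From now on, put $t=xyz-x^2-y^2-x^4$, $U=\mathbb A^3\setminus\{t=0\}$, and $A=k[x,y,z,t^{-1}]$. Let $X=\mathbb P(1,2,1,1)\supset\mathbb A^3$, where $x,y,z$ have weights $1,2,1$. The reduced divisor $D=X\setminus U$ has two components, of degrees $4$ and $1$. Since $K_X\sim\mathcal O(-5)$, the form
$$\Omega=\frac{dx\wedge dy\wedge dz}{t}=\frac{dx}{x}\wedge\frac{dy}{y}\wedge\frac{dt}{t}$$
has divisor $-D$.

So $(X,D)$ is crepant birational to a toric pair with torus coordinates $x,y,t$. In particular it is lc, and $U$ is affine log Calabi–Yau. Moreover $U^{\rm trop}=\mathbb R^3$ is the space of monomial valuations on $k[x^{\pm1},y^{\pm1},t^{\pm1}]\supset A$.

### 5.2. A quiver

Let $Q$ have vertices $0,1,2$, with two arrows $1\to0$ and two arrows $2\to0$. We use its complex representations. The Euler form, which computes $\dim\operatorname{Hom}-\dim\operatorname{Ext}^1$, is
$$\langle a,b\rangle=a_0b_0+a_1b_1+a_2b_2-2(a_1+a_2)b_0 .$$
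Inside the brackets, a representation stands for its dimension vector. Put $|a|=\sum|a_i|$ and
$$q(a)=\langle a,a\rangle=(a_1-a_0)^2+(a_2-a_0)^2-a_0^2 .$$
The set $\mathcal K=\{a\in\mathbb R^3_{\ge0}:q(a)\le0\}$ is a round convex cone. By the reverse Cauchy–Schwarz inequality, if $0\neq\alpha\in\mathcal K$ and $q(\alpha)=0$, then
$$\langle\alpha,\gamma\rangle+\langle\gamma,\alpha\rangle<0\qquad\text{for all }\gamma\in\mathcal K\setminus\mathbb R\alpha.\tag{3}$$

A representation $V$ is *exceptional* if $\operatorname{End}V=\mathbb C$ and $\operatorname{Ext}^1(V,V)=0$. It is then the general representation of its dimension vector. Write $\operatorname{ext}(a,b)$ for the generic, that is minimal, dimension of $\operatorname{Ext}^1$ between representations of dimensions $a$ and $b$. We use five classical facts.

* **(Q1)** [Sch, Theorem 5.4]. For general representations $M,N$ of dimensions $a,b$,
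$$\operatorname{ext}(a,b)=\max_{M'\subset M}(-\langle M',b\rangle)=\max_{N\twoheadrightarrow N'}(-\langle a,N'\rangle).$$
* **(Q2)** [Kac]. A general representation of a given dimension is a direct sum of representations with endomorphism ring $\mathbb C$, whose dimension vectors are uniquely determined. This is the *canonical decomposition*. Each of these vectors $b$ either has $q(b)\le0$, or has $q(b)=1$ and belongs to an exceptional representation.
* **(Q3)** [HR, Lemma 4.1]. If $M,N$ are indecomposable and $\operatorname{Ext}^1(N,M)=0$, then every nonzero map $M\to N$ is injective or surjective.
* **(Q4)** [CB]. Call $(a,b,c)$ an *exceptional triple* if its entries are, up to signs, the dimension vectors of three exceptional representations with no $\operatorname{Hom}$ or $\operatorname{Ext}^1$ from a later one to an earlier one. Exceptional triples are preserved by the move $(a,b)\mapsto(b,\langle a,b\rangle b-a)$ on adjacent entries, and by its inverse.
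* **(Q5)** (Auslander–Reiten duality). If $V$ is exceptional and not projective, then its translate $\tau V$ is exceptional. Moreover $\operatorname{Hom}(N,\tau V)\cong\operatorname{Ext}^1(V,N)^*$ and $\langle\,\cdot\,,\tau V\rangle=-\langle V,\cdot\,\rangle$.

Our valuations come from limits of exceptional dimension vectors. Such limits are studied in [Paq].

**Lemma 5.** *There are uncountably many $\alpha\in\mathbb R^3_{>0}$ with the following properties: the coordinates of $\alpha$ are linearly independent over $\mathbb Q$; $\alpha_1>\alpha_2$; $q(\alpha)=0$; and $\alpha=\lim d_n/|d_n|$, where $d_n=\dim V_n$ for exceptional representations $V_n$.*

*Proof.* Call a line in $\mathbb P^2(\mathbb R)$ *wild* if it is spanned by the first two entries of an exceptional triple $(a,b,c)$ with $|\langle a,b\rangle|\ge3$. Wild lines exist. The simple representations give the triple $(\mathbf e_1,\mathbf e_2,\mathbf e_0)$. Two moves give a triple beginning with $\mathbf e_1,\mathbf e_2+2\mathbf e_0$, and the pairing of these two vectors is $-4$.

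Let $\Lambda$ be the set of points of the conic $q=0$ that lie on a wild line. We show that $\Lambda$ is nonempty and has no isolated point.

Take a triple as above. After a sign change, $N=\langle a,b\rangle\ge3$. Define $a^{(j)}$ for $j\in\mathbb Z$ by
$$a^{(0)}=a,\qquad a^{(1)}=b,\qquad a^{(j+1)}=Na^{(j)}-a^{(j-1)}.$$
By (Q4), every $(a^{(j)},a^{(j+1)},c)$ is exceptional. We have $a^{(j)}=\lambda^j\xi_++\lambda^{-j}\xi_-$, where $\lambda>1$ is a quadratic irrational and $\xi_\pm$ are linearly independent, Galois conjugate vectors. Since $q(a^{(j)})=1$, the points $[\xi_\pm]$ are the two points of the conic on this line. In particular they are limits of classes of exceptional dimension vectors.

The integers $u_j=\langle a^{(j)},c\rangle$ are not all zero. Otherwise $c$ would lie in the kernel of the antisymmetrized Euler form, which is $\mathbb Z(\mathbf e_1-\mathbf e_2)$. This is impossible because $q$ is even on that kernel and $q(c)=1$. So the conjugate numbers $\langle\xi_\pm,c\rangle$ are both nonzero, and $|u_j|\to\infty$ as $j\to\pm\infty$.

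By (Q4), some exceptional triple begins with $a^{(j)},c$. The line through these vectors is therefore wild for $|j|\gg0$. The polynomial $q(a^{(j)}+rc)=1+u_jr+r^2$ then has a real root $r_j$ with $0<|r_j|<1$. The points $[a^{(j)}+r_jc]\in\Lambda$ lie off the original line and converge to $[\xi_\pm]$ as $j\to\pm\infty$.

Thus $\overline\Lambda$ is a nonempty perfect set, so it is uncountable. Only countably many points of the conic lie on rational lines, and we discard them. Finally, use the symmetry $1\leftrightarrow2$ of $Q$ to arrange $\alpha_1>\alpha_2$. ∎

Fix $\alpha$, $V_n$ and $d_n$ as in Lemma 5. Since $\alpha$ is irrational, $|d_n|\to\infty$. So we may assume that no $V_n$ is projective.

For exceptional $V$ and $\beta\in\mathbb R^3$, put
$$E_V(\beta)=\max_{V\twoheadrightarrow V''}(-\langle\beta,V''\rangle)+\max_{V'\subset V}(-\langle V',\beta\rangle).$$
This is a version of the $E$-invariant of [DWZ]. It is nonnegative, and it is the maximum of finitely many integral linear forms. By (Q1),
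$$E_V(b)=\operatorname{ext}(b,\dim V)+\operatorname{ext}(\dim V,b)\qquad\text{for }b\in\mathbb N^3.\tag{4}$$

**Lemma 6.** *Let $\gamma\in\mathbb R^3_{\geq0}$. Then $E_{V_n}(\gamma)/|d_n|\to0$ if and only if $\gamma\in\mathbb R\alpha$.*

*Proof.* The functions $E_{V_n}/|d_n|$ are uniformly Lipschitz, and by (4) they vanish at $d_n/|d_n|$. So their values at $\alpha$ tend to zero. This proves "if".

Conversely, assume that the limit is zero. Since $E_{V_n}(\gamma)\ge-\langle\gamma,d_n\rangle-\langle d_n,\gamma\rangle$, we get $\langle\gamma,\alpha\rangle+\langle\alpha,\gamma\rangle\ge0$. If $\gamma\in\mathcal K$, then (3) finishes the proof. Suppose that $\gamma\notin\mathcal K$.

Choose $g_m\in\mathbb N^3$ with $g_m/m\to\gamma$. We claim that there are an exceptional $Z$ and $\delta>0$ such that, for infinitely many $m$, the vector $\dim Z$ occurs at least $\delta m$ times in the canonical decomposition of $g_m$.

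Suppose not, and fix $\varepsilon>0$. Every vector $b$ in (Q2) has $q(b/|b|)\le|b|^{-2}$. So all but finitely many of them satisfy $\operatorname{dist}(b,\mathcal K)\le\varepsilon|b|$. The finitely many others are exceptional, so by assumption they contribute $o(m)$ to $g_m$. Distance to a convex cone is subadditive. Hence $\operatorname{dist}(\gamma,\mathcal K)\le\varepsilon|\gamma|$ for every $\varepsilon>0$, contradicting $\gamma\notin\mathcal K$. This proves the claim.

By (4), additivity of $\operatorname{Ext}^1$, and continuity,
$$E_{V_n}(\gamma)\ge\delta\,E_{V_n}(\dim Z)=\delta\,E_Z(d_n).$$
Dividing by $|d_n|$ and passing to the limit gives $E_Z(\alpha)=0$. A nonzero integral linear form cannot vanish at $\alpha$. So every nonzero form in the maximum defining $E_Z$ is negative at $\alpha$, and $E_Z$ vanishes near $\alpha$.

Thus $\operatorname{Ext}^1(Z,V_n)=\operatorname{Ext}^1(V_n,Z)=0$ for $n\gg0$. Also $|d_n|>|\dim Z|$ for $n\gg 0$. If there were nonzero maps in both directions, (Q3) would give $V_n\twoheadrightarrow Z\hookrightarrow V_n$. This contradicts $\operatorname{End}V_n=\mathbb C$.

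Therefore $\langle Z,d_n\rangle\langle d_n,Z\rangle=0$ for $n\gg0$. In the limit, $\langle Z,\alpha\rangle\langle\alpha,Z\rangle=0$. The Euler form is nondegenerate, so this contradicts the linear independence of the coordinates of $\alpha$. ∎

### 5.3. Regular functions from representations

For a representation $M$ of dimension $m$, consider its $F$-polynomial [CC, DWZ]
$$F_M=\sum_e\chi(\operatorname{Gr}_eM)\,T_0^{e_0}T_1^{e_1}T_2^{e_2}.$$
Here $\operatorname{Gr}_eM$ is the variety of subrepresentations of dimension $e$, and $\chi$ is the Euler characteristic.

**Lemma 7.** *In (ii) and (iii), negative exponents are read as zero.*

*(i) A linear form has the same maximum on the exponents of $F_M$ as on the dimension vectors of subrepresentations of $M$.*

*(ii) The coefficient of $T_1^{e_1}T_2^{e_2}$ in $F_M$ is divisible by $(1+T_0)^{m_0-2(e_1+e_2)}$.*

*(iii) The coefficient of $T_0^{e_0}$ in $F_M$ is divisible by $\prod_{i=1,2}(1+T_i)^{m_i-2(m_0-e_0)}$.*

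*Proof.* (i) By continuity we may assume that the form is injective on $\mathbb Z^3$. If subrepresentations $W,W'$ both maximize it, then so do $W\cap W'$ and $W+W'$. Hence $W=W'$, and the corresponding coefficient of $F_M$ is $1$.

(ii) Fix subspaces $W_1,W_2$ of dimensions $e_1,e_2$. Then $W_0$ is any subspace containing the sum $I$ of their images, and $\dim I\le2(e_1+e_2)$. These choices contribute $T_0^{\dim I}(1+T_0)^{m_0-\dim I}$. Now stratify the space of pairs $(W_1,W_2)$ by $\dim I$.

(iii) Fix $W_0$. For $i=1,2$, the space $W_i$ is any subspace of the intersection $J_i$ of the two preimages of $W_0$, and $\dim J_i\ge m_i-2(m_0-e_0)$. These choices contribute $\prod_i(1+T_i)^{\dim J_i}$. Stratify again. ∎

Let $K=k(\!(t)\!)$. By Hensel's lemma,
$$P(x):=x^4+x^2+t=(x^2+c_1)(x^2+c_2),\qquad c_1\in t+t^2k[[t]],\quad c_2\in1+tk[[t]].$$
Put
$$A_K=K[x,y,z]/(xyz-P(x)-y^2)\subset K[x^{\pm1},y^{\pm1}],$$
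and substitute
$$T_0=t/y^2,\qquad T_1=x^2/c_1,\qquad T_2=x^2/c_2 .$$
Then $1+T_0=(t+y^2)/y^2$ and $(1+T_1)(1+T_2)=P(x)/t$.

We parametrize $U^{\rm trop}$ linearly by $\beta\in\mathbb R^3$. Let $w_\beta$ be the monomial valuation whose values on $t/y^2$, $x^2/t$, $x^2$ are $-\langle\beta,\mathbf e_0\rangle$, $-\langle\beta,\mathbf e_1\rangle$, $-\langle\beta,\mathbf e_2\rangle$. Explicitly,
$$w_\beta(x)=-\tfrac12\beta_2,\qquad w_\beta(y)=\tfrac12(\beta_0-\beta_1-3\beta_2),\qquad w_\beta(t)=\beta_1-\beta_2 .$$
If $\beta_1>\beta_2$, then $w_\beta$ extends to a Gauss valuation on $K[x^{\pm1},y^{\pm1}]$. The initial forms of $T_0,T_1,T_2$ are the algebraically independent monomials $t/y^2$, $x^2/t$, $x^2$. So for coefficients $a_e\in k$,
$$w_\beta\Big(\sum a_eT^e\Big)=-\max_{a_e\ne0}\langle\beta,e\rangle.\tag{5}$$

**Lemma 8.** *Let $V$ be exceptional and not projective, of dimension $d$. Put $G_V=T^{-d}F_{V\oplus\tau V}$. Then $G_V\in A_K$. There is a convex function $H_V$ on $\mathbb R^3$, equal to $E_V$ on $\mathbb R^3_{\ge0}$, such that $w_\beta(G_V)=-H_V(\beta)$ whenever $\beta_1>\beta_2$.*

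*Proof.* By (Q5), $d'=\dim\tau V$ satisfies $d_0'=2(d_1+d_2)-d_0$ and $d_i'=2d_0'-d_i$ for $i=1,2$. So $m=d+d'$ satisfies
$$m_0=2(d_1+d_2),\qquad m_1=m_2=2m_0-2d_0 .$$
Hence $T^{e-d}$ has $x$-degree $-(m_0-2(e_1+e_2))$ and $y$-degree $-(m_1-2(m_0-e_0))$.

By Lemma 7, for $j>0$ the coefficient of $x^{-j}$ in $G_V$ is divisible by $(t+y^2)^j$. Likewise the coefficient of $y^{-j}$ is divisible by $P(x)^j$. We have
$$(t+y^2)/x=yz-x-x^3,\qquad P(x)/y=xz-y.\tag{6}$$
Therefore $G_V\in A_K[1/y]\cap A_K[1/x]$. This intersection equals $A_K$, because the ideal $(x,y)$ contains the unit $t$.

By (5) and Lemma 7(i), $w_\beta(G_V)=-H_V(\beta)$, where
$$H_V(\beta)=\Big(\max_{W\subset V}\langle\beta,W\rangle-\langle\beta,d\rangle\Big)+\max_{W\subset\tau V}\langle\beta,W\rangle .$$
This function is convex. At $b\in\mathbb N^3$, (Q1) shows that the first summand is $\operatorname{ext}(b,d)$ and that the second is $\langle b,d'\rangle+\operatorname{ext}(b,d')$. The latter is the generic dimension of $\operatorname{Hom}(N,\tau V)$ for $\dim N=b$, which equals $\operatorname{ext}(d,b)$ by (Q5). By (4), homogeneity and continuity, $H_V=E_V$ on $\mathbb R^3_{\ge0}$. ∎

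### 5.4. The valuation $v=w_\alpha$ is maximal

Suppose $v\preceq w_\beta$. Since $t$ is a unit of $A$,
$$\beta_1-\beta_2=\alpha_1-\alpha_2>0.\tag{7}$$
The inequality $v\le w_\beta$ extends from $A$ to $A_K$, by truncating the Laurent series coefficients at high order. Applying it to $G_{V_n}$ gives $H_{V_n}(\beta)\le H_{V_n}(\alpha)$.

Choose $0<\varepsilon<1$ such that $\gamma=(1-\varepsilon)\alpha+\varepsilon\beta$ lies in $\mathbb R^3_{>0}$. By convexity of $H_{V_n}$ and Lemma 8,
$$0\le E_{V_n}(\gamma)\le E_{V_n}(\alpha).$$
Using both directions of Lemma 6, we get $\gamma\in\mathbb R\alpha$. Hence $\beta\in\mathbb R\alpha$, and (7) forces $\beta=\alpha$. So $v$ is maximal.

### 5.5. The valuation $v$ is not finitely generated

The numbers $v(x),v(y),v(t)$ are linearly independent over $\mathbb Q$. So each $0\ne f\in A$ has a unique term $c\,x^iy^jt^l$ of least value. Put $\nu(f)=(i,j,l)$.

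**Lemma 9.** *The exponents $i$ and $j$ are not both negative.*

*Proof.* Choose an open ball $B$ around $\alpha$, contained in $\mathbb R^3_{>0}\cap\{\beta_1>\beta_2\}$. Take it so small that $c\,x^iy^jt^l$ is the unique term of $f$ of least $w_\beta$-value for every $\beta\in B$. We construct a curve from a suitable representation and take the norm of $f$ along it.

*Step 1: a semistable representation.* Consider
$$h_n(\beta)=\max_{W\subset V_n}\langle\beta,W\rangle-\langle\beta,d_n\rangle .$$
We have $0\le h_n\le E_{V_n}$. So $h_n$ vanishes at $d_n/|d_n|$, which lies in $B$ for $n\gg0$. Since $\langle\alpha,\alpha\rangle=0$, some $\gamma\in B$ has $\langle\gamma,\alpha\rangle<0$. Then $h_n(\gamma)\ge-\langle\gamma,d_n\rangle>0$ for $n\gg0$.

Hence $h_n$ is not linear on $B$. So at some $\beta\in B$, two distinct subrepresentations $W,W'$ attain the maximum. Then $W\cap W'$ and $W+W'$ attain it too. The nonzero representation $M=(W+W')/(W\cap W')$, of dimension $m$, satisfies
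$$\langle\beta,m\rangle=0,\qquad \langle\beta,M'\rangle\le0\quad\text{for all }M'\subset M.\tag{8}$$

Since $\beta_1,\beta_2>0$, condition (8) shows that no nonzero $M'\subset M$ has $M'_0=0$. Thus $m_0>0$, and $\Phi=y^{2m_0}F_M\in K[x,y]$ is monic of degree $2m_0$ in $y$. Directly from the definition of $F_M$,
$$\Phi(0,y)=(y^2+t)^{m_0},\qquad \Phi(x,0)=t^{m_0}(1+T_1)^{m_1}(1+T_2)^{m_2}.\tag{9}$$

*Step 2: the norm of $f$ is a polynomial.* Let $\eta$ be a root of $\Phi(x,\cdot)$ in $\overline{K(x)}$. It is nonzero and integral over $K[x]$. We claim that
$$\zeta=\frac{P(x)+\eta^2}{x\eta}$$
is also integral over $K[x]$. Let $\mu$ be a discrete valuation of $K(x,\eta)$ that is nonnegative on $K[x]$, and hence trivial on $K$. We must show $\mu(\zeta)\ge0$. This is clear if $\mu(x)=\mu(\eta)=0$.

Suppose $\mu(x)>0$. By (9), $\mu(\eta)=0$. By Lemma 7(ii), with $T_0=t/\eta^2$,
$$0=(1+T_0)^{m_0}+\sum_{e\ge1}x^{2e}(1+T_0)^{\max(m_0-2e,0)}p_e(T_0)$$
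for some polynomials $p_e$ over $K$. If $\mu(1+T_0)<\mu(x)$, the first term would have strictly smaller value than all the others, which is impossible. So $\mu((t+\eta^2)/x)\ge0$. The first identity in (6) gives $\mu(\zeta)\ge0$.

Suppose $\mu(\eta)>0$. By (9), $\mu(1+T_a)>0$ for some $a\in\{1,2\}$. Since $c_1,c_2$ are distinct and nonzero, both $x$ and $1+T_{3-a}$ are $\mu$-units. By Lemma 7(iii),
$$0=\Phi(x,0)+\sum_{e\ge1}\eta^{2e}(1+T_a)^{\max(m_a-2e,0)}p'_e(x)$$
for some $p'_e\in K[x]$. As before, this forces $\mu(1+T_a)\ge\mu(\eta)$. So $\mu(P(x)/\eta)\ge0$. The second identity in (6) gives $\mu(\zeta)\ge0$. This proves the claim.

Now $f$ is a polynomial in $x,y,z$ over $K$. View it in $K[x^{\pm1},y^{\pm1}]$ and take the product over all $2m_0$ roots, with multiplicity. The result lies in $K(x)$ and is integral over $K[x]$, so
$$\mathrm N(f):=\prod_\eta f(x,\eta)\in K[x].$$

*Step 3: the leading term of the norm.* Restrict $w=w_\beta$ to $K(x)$ and extend it to $\overline{K(x)}$. Write $g\sim g'$ if $w(g/g'-1)>0$.

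By (8), every monomial of $F_M$ has nonnegative $w_\beta$-value. The part of $F_M$ of highest $y$-degree is $1$. The part of lowest $y$-degree is $T_0^{m_0}(1+T_1)^{m_1}(1+T_2)^{m_2}$. Since $w(T_a)=-\beta_a<0$ for $a=1,2$, its value is $-\langle\beta,m\rangle=0$. So the Newton polygon of $\Phi(x,\cdot)$ is a single segment, and every root satisfies $w(\eta)=w_\beta(y)$.

It follows that $f(x,\eta)\sim c\,x^i\eta^jt^l$. Also $\prod\eta=\Phi(x,0)\sim c'x^{2(m_1+m_2)}$ for some $c'\in K^\times$. Therefore
$$\mathrm N(f)\sim c''x^{2m_0i+2(m_1+m_2)j},\qquad c''\in K^\times .$$
Since $\mathrm N(f)$ is a polynomial and $w$ is a Gauss valuation on $K(x)$, the exponent is nonnegative. As $m_0>0$, the lemma follows. ∎

The semigroup $\nu(A\setminus\{0\})$ misses the open cone $\{i<0,\ j<0\}$. So it spans a proper convex cone in $\mathbb R^3$. Hence there is $0\ne u\in\mathbb R^3$ with
$$\partial_uf=u\cdot\nu(f)\ge0\qquad\text{for all }0\ne f\in A.$$

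Suppose that $\operatorname{gr}_vR$ is generated by the initial forms of finitely many $f_a\in A_{m_a}$. Each $A_m$ is finite-dimensional, so repeated subtraction of initial terms terminates. It expresses every $f\in A$ as a linear combination of monomials in the $f_a$, each of $v$-value at least $v(f)$.

For small $\varepsilon>0$, we have $(v+\varepsilon u)(f_a)\ge v(f_a)$ for all $a$. Hence $v\preceq v+\varepsilon u$, contradicting §5.4. So $v$ is not finitely generated. Lemma 5 provides uncountably many such $v$, pairwise non-proportional.

### 5.6. Higher dimensions

The variety $U'=U\times\mathbb G_m^{n-3}$ is affine log Calabi–Yau, with compactification $X\times(\mathbb P^1)^{n-3}$. Its lc places are the monomial valuations in $x,y,t$ and the torus coordinates $s_1,\dots,s_{n-3}$.

Let $v'$ be any lc place extending $v$. If $v'\preceq w'$, then $w'$ agrees with $v'$ on the units $s_i$, and it restricts to $v$ by §5.4. So $v'$ is maximal.

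By Theorem A(1), $\operatorname{gr}_vA$ is not finitely generated. Hence neither is
$$\operatorname{gr}_{v'}\mathcal O(U')=(\operatorname{gr}_vA)[s_1^{\pm1},\dots,s_{n-3}^{\pm1}].$$
So $v'$ is not finitely generated. This completes the proof of Theorem B. ∎

## 6. Proof of Corollary C

Let $v$ be as in §5. In each case we realize $U$ or $U\times\mathbb G_m$ as an open set $\{h\ne0\}\subset Y$.

*The threefold.* Put $\tilde x=t^mx$, $\tilde y=t^{2m}y$, $\tilde z=t^mz$, and $h=t$. The functions $\tilde x,\tilde y,\tilde z,t$ satisfy the equation of $Y$ and identify $\{h\neq0\}$ with $U$. They all have positive $v$-value for $m\gg0$. The fibre $t=0$ is reduced and its complement is smooth, so the hypersurface $Y$ is normal. Its canonical sheaf is generated by
$$\frac{d\tilde x\wedge d\tilde y\wedge dt}{\tilde x\tilde y}=h\,\Omega.$$

*Affine four-space.* Use the coordinates $s_1x,\ s_1^2y,\ s_1z,\ s_1$. The function $h=s_1^5t$ is a polynomial in them, and $\{h\ne0\}=U\times\mathbb G_m$. The standard volume form is $h\,\Omega\wedge ds_1/s_1$. Extend $v$ as in §5.6, with $v(s_1)$ so large that all four coordinates have positive value.

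In both cases $v$ is centred at $o$. The formulas for the volume forms show that $(Y,\operatorname{div}h)$ is lc. They also show that its lc places are exactly the points of $\{h\neq0\}^{\rm trop}$ that are centred on $Y$. Since $\{h\ne0\}$ is smooth, $Y$ is klt. Let $\operatorname{ld}_Y$ denote log discrepancy. Then $\operatorname{ld}_Y(w)\ge w(h)$ for every valuation $w$ centred on $Y$, with equality exactly for these lc places.

Put $\mathfrak a_p=\{f\in\mathcal O(Y):v(f)\ge p\}$. Recall from [JM, Xu20] that
$$\operatorname{lct}(\mathfrak a_\bullet)=\inf_w\frac{\operatorname{ld}_Y(w)}{w(\mathfrak a_\bullet)},\qquad w(\mathfrak a_\bullet)=\inf_p\frac{w(\mathfrak a_p)}{p}.$$
We have $v(\mathfrak a_\bullet)=1$. Suppose $w(\mathfrak a_\bullet)=1$. Since $f^p\in\mathfrak a_{\lfloor pv(f)\rfloor}$ for every $p$ and every nonzero $f$, we get $w\ge v$ on $\mathcal O(Y)$. Therefore
$$\operatorname{ld}_Y(w)\ge w(h)\ge v(h)=\operatorname{ld}_Y(v).$$
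So $v$ computes the threshold.

If $w$ computes it too, then $w$ is an lc place and $w(h)=v(h)$. Hence $w\ge v$ on $\mathcal O(Y)[1/h]$, and maximality gives $w=v$.

Finally, $\operatorname{gr}_v\mathcal O_{Y,o}=\operatorname{gr}_v\mathcal O(Y)$. Inverting the initial form of $h$ gives $\operatorname{gr}_v(\mathcal O(Y)[1/h])$, which is not finitely generated by §5.6. So $\operatorname{gr}_v\mathcal O_{Y,o}$ is not finitely generated. ∎
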